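\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,palatino}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathcal{D}}

\begin{document}

\title{Contact structures with singularities: prescribing the leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $b^m$-contact structure splits its critical hypersurface $Z$ into two exact symplectic regions $R_\pm$, which meet along a contact submanifold $\Sigma$. It is known that $Z$ can be prescribed, and in dimension three so can $\Sigma$. We show that in every dimension $2n+1\geq 7$, and for every $m$, the homotopy class, the critical set and the splitting can be prescribed together whenever the pairs $(R_\pm,\Sigma)$ are $2$-connected. The only obstruction is an identity between Euler characteristics and a Chern number. The main ingredient is that every compact almost complex manifold of dimension $2n\geq 6$ built from handles of index at most $2n-3$ is a Liouville domain. Eliashberg's theorem gives this for index at most $n$. For arbitrary splittings, we reduce the problem to finding Liouville structures on the two halves separately. In dimension five the numerical identity alone is not sufficient.
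\end{abstract}

\maketitle

\section{Introduction}

A $b^m$-contact form on a manifold $M^{2n+1}$ is a contact form with a pole of order $m$ along a hypersurface $Z$, called the critical set. These forms were introduced by Miranda and Oms \cite{MO}, with examples coming from celestial mechanics and from geodesic flows. They define Jacobi structures, and therefore singular foliations. If we write the form along $Z$ as $\beta+u\,dz/z^m$, the leaves are the components of $M\setminus Z$, of $Z\setminus\Sigma$ and of $\Sigma=\{u=0\}\subset Z$. The foliation is thus recorded by $Z$ and by the two regions $R_\pm=\{\pm u\geq 0\}$.

The existence theorem of \cite{MO} realizes a given hypersurface of an almost contact manifold as the critical set of a $b^{2k}$-contact structure. For odd $m$ it requires a second, parallel copy of the hypersurface. Cardona and Oms \cite{CO} went further for $m=1$ and $Z$ separating: every formal $b$-contact structure is homotopic to a genuine one, and in dimension three the regions $R_\pm$ can be prescribed, subject to a condition on their Euler characteristics. In higher dimensions both papers obtain $R_\pm$ by making $Z$ convex as in \cite{HH,EP}, which does not allow one to choose these regions. Our aim is to choose them.

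A \emph{splitting} of $Z$ is a decomposition into two compact domains $R_\pm$ whose common boundary $\Sigma=R_+\cap R_-$ meets every component of $Z$. A \emph{formal $b^m$-contact form} is a pair $(\alpha,\omega)$ of $b^m$-forms of degrees $1$ and $2$ with $\alpha\wedge\omega^n\neq0$. It orients $Z$, and it makes $\xi=\ker\alpha$ a symplectic vector bundle.

\begin{theorem*}
Let $M$ be a closed manifold of dimension $2n+1\geq7$, let $Z\subset M$ be a closed two-sided hypersurface, and let $m\geq 1$. Fix a splitting of $Z$ such that both pairs $(R_\pm,\Sigma)$ are $2$-connected. A formal $b^m$-contact form is homotopic to a $b^m$-contact form inducing this splitting if and only if
\begin{equation}\label{eq:euler}
\langle c_n(\xi),[Z']\rangle=\chi(R_+\cap Z')-\chi(R_-\cap Z')
\end{equation}
for every component $Z'$ of $Z$.
\end{theorem*}

Here $2$-connected means that $\Sigma\to R_\pm$ is bijective on $\pi_0$ and $\pi_1$ and surjective on $\pi_2$.

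The regions $R_\pm$ of a $b^m$-contact form are always Liouville domains, so one has to know which manifolds carry such a structure. Eliashberg's theorem \cite{El,CE} covers almost complex manifolds $R^{2n}$, $n\geq3$, for which $(R,\partial R)$ is $(n-1)$-connected. Outside this range there are special families of examples, such as those of McDuff \cite{McD} and of Massot--Niederkr\"uger--Wendl \cite{MNW}; see \cite{BC} for a list. There is also the $h$-principle of Eliashberg--Murphy \cite{EMu}, but it needs an overtwisted concave boundary. To our knowledge, the following is the first general existence theorem for Liouville domains above the middle dimension.

\begin{theorem}\label{thm:liouville}
Let $R$ be a compact manifold of dimension $2n\geq6$ such that $(R,\partial R)$ is $2$-connected. Every non-degenerate $2$-form on $R$ is homotopic, through non-degenerate forms, to $d\lambda$, where $(R,\lambda)$ is a Liouville domain.
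\end{theorem}

The proof trades a handle of large index for handles of smaller index and one block. The block is a handle in the sense of Avdek \cite{Av}, modelled on a domain from \cite{MNW}. To match the contact boundaries of $R_+$ and $R_-$ we pass through a common overtwisted structure. Amalgamations of this kind are due to Lazarev \cite{La}; see also Conway--Etnyre \cite{CoEt}.

We do not know whether the $2$-connectivity can be dropped when $n\geq3$. Theorem \ref{thm:criterion} turns this into a question about Liouville domains alone. For $n=2$ the statement without a connectivity hypothesis is false, by Proposition \ref{prop:five}.

\textbf{Organization of this article:}
Section \ref{sec:examples} contains two examples, and Section \ref{sec:prelim} the results that we quote. In Section \ref{sec:formal} we interpret Equation \eqref{eq:euler}. In Section \ref{sec:matching} we assemble a $b^m$-contact form from two unrelated Liouville domains. Theorem \ref{thm:liouville} is proved in Section \ref{sec:handles} and the Main Theorem in Section \ref{sec:existence}. Section \ref{sec:open} describes what remains open. The appendix proves an embedding result for solvmanifolds.

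\section{Motivating examples}\label{sec:examples}

In both examples $M=S^{2n+1}$. Since $Z$ separates, the bundle ${}^{b^m}TM\oplus\R$ is isomorphic to $TM\oplus\R$ (see \cite{CO}; the bundle depends only on the parity of $m$). It is therefore trivial, and formal $b^m$-contact forms exist for every $m$. All of them have $c_n(\xi)=0$.

\subsection{Leaves that are not Weinstein}
Let $n\geq4$, let $Z=S^{2n-3}\times S^3$ bound a tubular neighbourhood of a standard sphere, and let $R_\pm=S^{2n-3}\times D^3_\pm$, where $D^3_\pm$ are the hemispheres. The Main Theorem realizes this splitting for every $m$. The two symplectic leaves have homology in degree $2n-3>n$, so they admit no Weinstein structure. In particular they cannot come from the approximation theorem of \cite{HH,EP}, which produces Weinstein regions.

\subsection{An obstruction in dimension five}

\begin{proposition}\label{prop:five}
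Let $Z=S^2\times S^2\subset S^5$ and $R_\pm=S^2\times D^2_\pm$. Then \eqref{eq:euler} holds for every formal $b^m$-contact form, but no $b^m$-contact form induces this splitting.
\end{proposition}

\begin{proof}
Both sides of \eqref{eq:euler} vanish. If the splitting were induced, $S^2\times D^2$ would be a Liouville domain by Lemma \ref{lem:genuine} below. But the only fillable contact structure on $S^2\times S^1$ is the standard one, and all its exact fillings are diffeomorphic to $D^3\times S^1$ \cite{El2,We}.
\end{proof}

\section{Preliminaries: a flexibility toolkit}\label{sec:prelim}

Fix a tubular neighbourhood $Z\times(-1,1)$ with coordinate $z$. The bundle ${}^{b^m}TM$ is generated near $Z$ by $TZ$ and $z^m\partial_z$, and it equals $TM$ away from $Z$. Sections of the exterior powers of its dual are $b^m$-forms. The $b^m$-form $\tau=dz/z^m$ is closed. A $b^m$-form $\alpha$ of degree one is \emph{$b^m$-contact} if $\alpha\wedge(d\alpha)^n\neq0$.

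An \emph{almost contact structure} in dimension $2j+1$ is a pair of ordinary forms $(\beta,\sigma)$ with $\beta\wedge\sigma^j\neq0$. Contact structures are cooriented, and each determines such a pair up to a contractible choice. A \emph{Liouville domain} is a compact manifold $V$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the vector field dual to $\lambda$ points outwards along $\partial V$. We round corners without comment.

\begin{definition}
Let $\sigma$ be a non-degenerate $2$-form on a compact manifold $V$. We call $(V,\sigma)$ \emph{realizable} if $\sigma$ is homotopic through non-degenerate forms to $d\lambda$, where $(V,\lambda)$ is a Liouville domain.
\end{definition}

\begin{theorem}[Borman--Eliashberg--Murphy \cite{BEM}]\label{thm:bem}\leavevmode
\begin{enumerate}
\item An almost contact structure which is genuine near a closed set is homotopic, relative to that set, to a contact structure.
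\item On a closed connected manifold, a path of almost contact structures joining two overtwisted contact structures is homotopic, with fixed ends, to a path of contact structures.
\end{enumerate}
\end{theorem}

The parametric theorem of \cite{BEM} is stated with a fixed overtwisted disc. To obtain (2), isotope one end of the path so that the two ends agree on a ball containing such a disc. The path can then be made constant on the ball, because $SO(2j+1)/U(j)$ is simply connected.

\begin{theorem}[Eliashberg \cite{El}, {\cite[Theorem 13.1]{CE}}]\label{thm:weinstein}
Let $2n\geq6$, and let $V'$ be obtained from a compact, possibly empty, manifold $V^{2n}$ by attaching a handle of index at most $n$. If $\sigma$ is non-degenerate on $V'$ and $(V,\sigma)$ is realizable, then so is $(V',\sigma)$.
\end{theorem}

\begin{theorem}[Casals--Murphy--Presas {\cite[Section 8]{CMP}}]\label{thm:cmp}
Let $(\Sigma,\zeta)$ be a closed connected contact manifold of dimension at least $5$. Then $\Sigma\times[0,1]$ has a Weinstein cobordism structure with convex end $(\Sigma,\zeta)$ and overtwisted concave end.
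\end{theorem}

Recall that the Liouville field of a Weinstein cobordism is gradient-like for a Morse function, and that its stable manifolds are isotropic.

A \emph{formal contact embedding} between contact manifolds $K$ and $Y$ is an embedding $\iota:K\to Y$ together with a homotopy of injective bundle maps from $d\iota$ to one that respects the contact distributions and their conformal symplectic structures. In equal dimensions this amounts to an embedding together with a path of almost contact structures from $\iota^*\zeta_Y$ to $\zeta_K$.

\begin{theorem}[Gromov {\cite[3.4.3]{Gr}}, {\cite[12.3]{EMi}}]\label{thm:gromov}
Let $K$ be compact with no closed component, and let $\dim Y=\dim K+2\geq5$. Every formal contact embedding $K\to Y$ is homotopic, through formal contact embeddings, to a genuine one.
\end{theorem}

The same holds for closed $K$ by \cite{CPP}, although we will not need this.

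\begin{theorem}[Wall \cite{Wa}]\label{thm:wall}
Let $W$ be a compact cobordism from $\partial_-W$, possibly empty, to $\partial_+W$. If $(W,\partial_+W)$ is $r$-connected and $r\leq\dim W-4$, then $W$ is built on $\partial_-W$ from handles of index at most $\dim W-r-1$.
\end{theorem}

\section{Formal structure on the critical set}\label{sec:formal}

Along $Z$, a formal $b^m$-contact form decomposes as $\alpha=\beta+u\tau$ and $\omega=\sigma+\gamma\wedge\tau$, where $u,\beta,\gamma,\sigma$ are forms on $Z$. Then
$$\alpha\wedge\omega^n=(u\sigma^n+n\beta\wedge\gamma\wedge\sigma^{n-1})\wedge\tau .$$
We orient $Z$ by the form in brackets and fix a positive volume form $\Omega$. Define a function $h$ and a vector field $X$ by
$$\sigma^n=h\,\Omega,\qquad n\beta\wedge\sigma^{n-1}=\iota_X\Omega .$$
Where $h\neq0$, the field $X/h$ is $\sigma$-dual to $\beta$. The condition on $(\alpha,\omega)$ becomes
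\begin{equation}\label{eq:contact}
uh-\gamma(X)>0 .
\end{equation}
For a genuine $b^m$-contact form, $\sigma=d\beta$ and $\gamma=du$.

Call a pair $(\beta,\sigma)$ \emph{regular} if $h$ and $X$ have no common zero. In that case the solutions $(u,\gamma)$ of \eqref{eq:contact} form a non-empty convex set. Hence the homotopy class of $(\alpha,\omega)$ along $Z$ is the same datum as the homotopy class of its regular pair.

Given a splitting, choose a collar $T=\Sigma\times[0,1]$ around $\Sigma$ whose coordinate $s$ increases towards $R_-$. Let $R'_\pm\cong R_\pm$ be the closure of $R_\pm\setminus T$.

\begin{definition}
A pair $(\beta,\sigma)$ is \emph{split} if $\pm h>0$ on $R'_\pm$ and $ds(X)>0$ on $T$. Its \emph{halves} are $(R'_\pm,\sigma)$.
\end{definition}

The condition on $T$ says that $(\beta,\sigma)$ restricts to a positive almost contact structure on each $\Sigma\times\{s\}$. The components involving $ds$ are unconstrained. So on $T$, up to homotopy, a split pair is just a path of almost contact structures on $\Sigma$.

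\begin{lemma}\label{lem:genuine}
For a $b^m$-contact form, the sets $R_\pm=\{\pm u\geq0\}$ form a splitting. Its pair is homotopic to a split pair $(\beta',d\beta')$ such that $(R'_\pm,\beta')$ are Liouville domains.
\end{lemma}

\begin{proof}
By \eqref{eq:contact}, $X(u)<0$ on $\Sigma=\{u=0\}$. So $\Sigma$ is a hypersurface, and $ds(X)>0$ on a thin collar. For any function $g>0$, the pair $(g\beta,d(g\beta))$ comes from $g\alpha$. It is therefore regular and homotopic to $(\beta,d\beta)$, and its vector field is $g^nX$. Take $g=1/|u|$ on $R'_\pm$ and $\beta'=g\beta$. Then
$$(d\beta')^n=\pm|u|^{-n-1}\,(uh-X(u))\,\Omega\quad\text{on } R'_\pm .$$
The Liouville field is a positive multiple of $\pm X$, so it points outwards. By Stokes' theorem, $\Sigma$ meets every component of $Z$.
\end{proof}

\begin{lemma}\label{lem:euler}
The pair of a formal $b^m$-contact form is homotopic to a split pair if and only if \eqref{eq:euler} holds.
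\end{lemma}

\begin{proof}
We may assume $Z$ connected. On $E=\R\partial_r\oplus TZ$ put $\rho=\sigma+dr\wedge\beta$. Then $\rho^n=\iota_\ell(dr\wedge\Omega)$, where $\ell=h\partial_r-X$. So regular pairs are the same as $2$-forms $\rho$ of rank $2n$, and $\ell$ spans the kernel. The map $\rho\mapsto\ell$ is equivariant under $SL(2n+1)$, which acts transitively on non-zero vectors. Hence every homotopy of the nowhere zero section $\ell$ lifts to a homotopy of regular pairs. Note that being split is a condition on $\ell$ alone, and that sections satisfying it exist.

The form $\omega+dr\wedge\alpha$ is symplectic on $\R\oplus{}^{b^m}TM|_Z$ and restricts to $\rho$ on the hyperplane $E$. Thus $E/\ell\oplus\mathbb C\cong\xi\oplus\mathbb C$, and the Euler number of $E/\ell$ is $\langle c_n(\xi),[Z]\rangle$. Two sections of the $S^{2n}$-bundle of $E$ are homotopic exactly when their difference class in $H^{2n}(Z;\ZZ)=\ZZ$ vanishes, and their Euler numbers differ by twice this class. So the Euler number determines $\ell$ up to homotopy.

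It remains to compute this number for a split section, where we may take $X$ generic. The section $\partial_r$ of $E/\ell$ vanishes at the zeros of $X$. Over $R'_\pm$ we have $E/\ell\cong TZ$, with orientation $\pm\Omega$, and $\partial_r$ becomes the outward field $X/h$. The Poincar\'e--Hopf theorem gives $\chi(R_+)-\chi(R_-)$.
\end{proof}

\section{Matching two Liouville domains}\label{sec:matching}

The next criterion has no connectivity hypothesis. It does not ask the two Liouville domains to induce the same contact structure on $\Sigma$.

\begin{theorem}\label{thm:criterion}
Let $n\geq3$ and fix any splitting of $Z$. A formal $b^m$-contact form is homotopic to a $b^m$-contact form inducing this splitting if and only if its pair is homotopic to a split pair with realizable halves.
\end{theorem}

Steps 2 and 3 below follow the usual proof that a gradient-like characteristic foliation with no retrograde trajectory is convex \cite{Gi,HH}.

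\begin{proof}
Necessity is Lemma \ref{lem:genuine}. For the converse, deform $\sigma$ to $d\lambda_\pm$ on $R'_\pm$, where $\lambda_\pm$ are Liouville forms. At the same time, deform the outward field dual to $\beta$ linearly to the Liouville field. This homotopy extends over $T$ through split pairs. So we may assume that the pair is $(\lambda_\pm,d\lambda_\pm)$ on $R'_\pm$. On $T$ it is then a path $p$ of almost contact structures from $\zeta_+$ to $\zeta_-$, the contact structures on $\partial R'_\pm$. We work on each component of $T$ separately.

\emph{Step 1: a $1$-form in the right class.}
Cut $T$ into three consecutive layers $T_1,T_2,T_3$. By Theorem \ref{thm:cmp}, give $T_1$ a Weinstein form $\mu_+$ whose convex end is $\zeta_+$ at $s=0$, and give $T_3$ a Weinstein form $\mu_-$ whose convex end is $\zeta_-$ at $s=1$. Both concave ends face $T_2$ and are overtwisted. We have $h<0$ on $T_1$ and $h>0$ on $T_3$.

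Keeping $d\mu_\pm$ fixed, we can deform $\mu_\pm$ linearly, relative to the ends, until $ds(X)>0$. The pairs $(\mu_\pm,d\mu_\pm)$ are thus homotopic to paths $p_1$ and $p_3$ of almost contact structures. By Theorem \ref{thm:bem}(2), the path $p_1^{-1}\,p\,p_3^{-1}$ is homotopic to a path of contact forms $a_s$, which we regard as a $1$-form on $T_2$.

In collars given by the Liouville flows, the forms on the two sides of each junction are positive multiples of one contact form. After rescaling inside $T$ near the junctions, $\lambda_+,\mu_+,a_s,\mu_-,\lambda_-$ fit together into a smooth form $\beta$. By construction, $(\beta,d\beta)$ is a regular pair homotopic to the given one. On $T$ its field $X$ is gradient-like for a Morse function, and it runs from $s=0$ to $s=1$. Its zeros lie in $T_1$, with $h<0$, and in $T_3$, with $h>0$.

\emph{Step 2: reordering the zeros.}
The unstable manifolds of the zeros in $T_1$ and the stable manifolds of the zeros in $T_3$ meet a level of $T_2$ in isotropic submanifolds. These have dimension at most $n-1$, while $\dim\Sigma=2n-1$. Since contact vector fields span $T\Sigma$, a generic contact isotopy makes the first family disjoint from the second.

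We may assume that $a_s=a$ is constant on some interval. Replacing $a$ there by $a+G_s\,ds$ makes $X$ proportional to $\partial_s-X_{G_s}$, where $X_{G_s}$ is the contact field of $G_s$. This inserts any contact isotopy into the flow without changing the path of structures on the levels. We can therefore arrange that no trajectory runs from a zero in $T_1$ to a zero in $T_3$.

By the rearrangement theorem \cite[\S4]{Mi}, $X$ is gradient-like for a Morse function $f$ on $T$, constant on each end, such that
\begin{itemize}
\item $f<0$ at $s=0$ and at the zeros in $T_3$;
\item $f>0$ at $s=1$ and at the zeros in $T_1$.
\end{itemize}
Extend $f$ to $Z$ with $X(f)\geq0$, negative on $R'_+$ and positive on $R'_-$. Then $hf<0$ wherever $X(f)=0$.

\emph{Step 3: the function $u$.}
For $u=-\sinh(Cf)$, with $C>0$, we get
$$uh-X(u)=\cosh(Cf)\,\big(C\,X(f)-h\tanh(Cf)\big).$$
This is positive on $\{hf<0\}$. On the compact complement $X(f)$ has a positive lower bound, so the expression is positive there for large $C$. Thus $\beta+u\tau$ is $b^m$-contact near $Z$, with positive region $\{f\leq0\}$.

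\emph{Step 4: the splitting has not changed.}
We claim that $T_+=T\cap\{f\leq0\}$ is a product. The manifold $T$ is obtained from $T_+$ by attaching handles of index at least $n\geq3$. Likewise, $T_+$ is built on $\{f=0\}$ from handles of index at least $n$. Hence both ends of $T_+$ include into it by isomorphisms on $\pi_1$, and this group is $\pi_1\Sigma$.

The handles of $T_+$ correspond to the zeros in $T_3$. For this step only, perturb $X$ to be Morse--Smale on $T_3$. A trajectory joining two of these zeros stays both in $T_3$ and in $T_+$. So $T_+$ and $T_3$ have the same based Morse complex over $\ZZ[\pi_1\Sigma]$. Since $T_3$ is a product, this complex is acyclic with trivial torsion, and the $s$-cobordism theorem proves the claim. After an isotopy of $Z$ we may therefore assume $\{f\leq0\}=R_+$.

\emph{Step 5: extension.}
The given formal form is now homotopic to one that equals $\beta+u\tau$, with its differential, near $Z$. Apply Theorem \ref{thm:bem}(1) on $M\setminus Z$, relative to a closed neighbourhood of $Z$.
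\end{proof}

\section{Liouville handles above the middle dimension}\label{sec:handles}

In this section we extend Theorem \ref{thm:weinstein}.

\begin{theorem}\label{thm:handle}
Let $2n\geq6$, and let $V'$ be obtained from $V^{2n}$ by attaching a handle of index $d\leq2n-3$. If $\sigma$ is non-degenerate on $V'$ and $(V,\sigma)$ is realizable, then so is $(V',\sigma)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
By Theorem \ref{thm:wall} with $r=2$, the manifold $R$ is built from handles of index at most $2n-3$. Apply Theorem \ref{thm:handle} to each of them.
\end{proof}

By Theorem \ref{thm:weinstein}, we only need to treat $n<d\leq 2n-3$. Put $e=2n-d$, so that $3\leq e\leq n-1$ and $d\geq5$.

\subsection{The block}
We first recall the domains of \cite{MNW}. Fix a totally real number field of degree $k\geq2$. Its real embeddings identify its ring of integers with a lattice $\mathcal O\subset\R^k$. Let $\Lambda$ be a subgroup of finite index in the totally positive units. It acts on
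$$\{t\in\R^k:\textstyle\sum t_i=0\}\times\R^k/\mathcal O\qquad\text{by}\qquad \varepsilon\cdot(t_i,\theta_i)=(t_i-\log\varepsilon_i,\ \varepsilon_i\theta_i).$$
By Dirichlet's unit theorem, the quotient $Q$ is a bundle of $k$-tori over a $(k-1)$-torus. The forms $dt_1,\dots,dt_{k-1}$ and $e^{t_i}d\theta_i$ descend to a coframe of $Q$. On $L=Q\times[-1,1]$, with last coordinate $s$, consider
$$\lambda_L=\sum_{i<k}e^{t_i}d\theta_i+s\,e^{t_k}d\theta_k .$$
The form $d\lambda_L$ is symplectic, and the Liouville field is $\sum_{i<k}\partial_{t_i}+ks\,\partial_s$. So $L$ is a Liouville domain.

Products of $Q$, circles and discs will always carry the product frame. An embedding of a framed manifold into a Euclidean space of the same dimension is \emph{frame-preserving} if its differential is null-homotopic as a map to the general linear group.

\begin{proposition}\label{prop:embedding}
For a suitable $\Lambda$, there is a frame-preserving embedding $Q\times D^3\to\R^{2k+2}$.
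\end{proposition}

This is proved in Appendix \ref{app}, and we fix such a $\Lambda$. Let $a=1$ if $d$ is odd and $a=2$ if $d$ is even. Put $2k=d-a\geq4$ and $2b=e-2-a\geq0$. Define
$$P=Q\times(S^1)^a,\qquad F=L\times(D^*S^1)^a\times D^{2b}\cong P\times D^{e-1}.$$
Then $\dim P=d-1$. With the product form $\lambda_F$, the manifold $F$ is a Liouville domain of dimension $2n-2$ with skeleton $P$. Along $P$, the form $d\lambda_F$ has constant coefficients in the product frame. We will use
\begin{align*}
N&=F\times[-1,1] &&\text{with the contact form } \lambda_F+dw,\\
H&=F\times[-1,1]^2 &&\text{with the form } \lambda_H=\lambda_F+2y\,dx+x\,dy.
\end{align*}
We call $H$ the \emph{block}. Its Liouville field points inwards along the two \emph{ends} $\{x=\pm1\}$, each a copy of the contact manifold $N$, and outwards along the other faces.

An unknotted solid torus with one full twist is a frame-preserving embedding $S^1\times D^2\to\R^3$. Using it $a$ times, followed by Proposition \ref{prop:embedding}, we get a frame-preserving embedding
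\begin{equation}\label{eq:N}
N\cong P\times D^e\longrightarrow\R^{2n-1}.
\end{equation}

\subsection{Attaching the block}

\begin{lemma}\label{lem:hyp}
Let $Y$ be a contact manifold of dimension $2n-1$. Every formal contact embedding $N\sqcup N\to Y$ is homotopic, through formal contact embeddings, to a genuine one.
\end{lemma}

\begin{proof}
We treat both copies of $N$ at once. Write $F=F_0\times D^*S^1$ and $N=F_0\times N_3$. The contact form is $\lambda_0+\alpha_3$, where $\alpha_3=dw+p\,d\varphi$. Let $c$ be the transverse circle $\{p=1/2,\ w=0\}\subset N_3$. Then $K=F_0\times c$ is a contact submanifold of codimension two with non-empty boundary.

Apply Theorem \ref{thm:gromov} to $K$ and extend the homotopy to $N$, which is a tubular neighbourhood of $K$. The formal data identify the conformal symplectic normal bundles of $K$ and of its image. By the contact neighbourhood theorem \cite[Section 2.5]{Ge}, a further homotopy makes the formal embedding $\iota$ genuine on a neighbourhood $U$ of $K$.

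It now suffices to find a contact embedding $j:N\to U$ which is homotopic to the identity through formal contact embeddings $N\to N$. Indeed, $\iota\circ j$ is then the required embedding. The contact flow generated by the Liouville field of $F$ plus $w\partial_w$ compresses $N$, in negative time, into any neighbourhood of $P$. So it is enough to construct $j$ near $P$.

Choose a Legendrian knot in $N_3$ that is $C^0$-close and smoothly isotopic to $c$, and stabilize it until its rotation number is zero. Let $\kappa$ be an embedding of a neighbourhood of the zero section onto a neighbourhood of this knot, with $\kappa^*\alpha_3=\alpha_3$. Then $j=\mathrm{id}\times\kappa$ is a contact embedding with image in $U$.

The map $\kappa$ is smoothly isotopic to an $l$-fold twist of the normal discs of the zero section. The class of $d\kappa$ in $\pi_1SO(3)$ is both $l$ and the rotation number modulo $2$, so $l$ is even. Adding the coordinate $s$ of $L$ to the normal discs, we can undo the twist in $SO(3)$. This gives an isotopy $j_t$ from the inclusion to $j$ that involves only the coordinates $(s,\varphi,p,w)$.

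We must show that the loop $j_t^*\zeta_N$ of almost contact structures is contractible. Let $\omega_0$ be the form with constant coefficients in the frame of $F_0$ that equals $d\lambda_0$ along the skeleton. Near $P$, deform $\zeta_N$ linearly to $(\alpha_3,\omega_0+d\alpha_3)$. The map $j$ preserves every structure in this deformation, so we may use the last one. Along $P$ the loop then depends only on $(\varphi,t)$. It is a map from a $2$-torus to
$$\mathcal J=GL^+(2n-1)/Sp(2n-2).$$
The space $\mathcal J$ is simply connected, and $\pi_2\mathcal J$ injects into $\pi_1Sp(2n-2)=\ZZ$ because $\pi_2GL^+=0$. The image of our torus in $\ZZ$ is the degree of $dj$ on the contact planes along the $\varphi$-circle. This is the rotation number, which is zero.
\end{proof}

\begin{lemma}\label{lem:attach}
Let $V\cup H$ be obtained by gluing the ends of $H$ to $\partial V$, and let $\sigma$ be non-degenerate on $V\cup H$. If $(V,\sigma)$ is realizable and $\sigma|_H$ is homotopic to $d\lambda_H$, then $(V\cup H,\sigma)$ is realizable.
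\end{lemma}

\begin{proof}
Insert a neck $(N\sqcup N)\times[0,1]$ between $V$ and $H$. Deform $\sigma$ to $d\lambda_V$ on $V$, where $\lambda_V$ is a Liouville form, and to $d\lambda_H$ on $H$. On the neck, $\sigma=dt\wedge\beta_t+\sigma_t$ is a path of almost contact structures. So the gluing is described by a formal contact embedding $N\sqcup N\to\partial V$. Homotopic formal embeddings give the same manifold and form, up to diffeomorphism and homotopy. By Lemma \ref{lem:hyp} we may assume that the embedding is genuine.

Now we attach $H$ as in \cite{Av}. Move $\partial V$ in the completion of $V$ so that the contact forms agree on the ends, and glue along the Liouville flows. The Liouville field points outwards along every remaining face, so the result is a Liouville domain.
\end{proof}

\subsection{Trading a handle for a block}

\begin{proof}[Proof of Theorem \ref{thm:handle}]
We use induction on $d$, starting from Theorem \ref{thm:weinstein}. Let $\DD=D^d\times D^e$ be the handle and $A=S^{d-1}\times D^e\subset\partial V$ its attaching region.

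\emph{Step 1: placing the block.}
Translate the embedding \eqref{eq:N} into $\{x_1>0\}$ and sweep it through the angle $\pi$ in the $(x_1,x_{2n})$-plane. This is a frame-preserving embedding of $H\cong N\times[-1,1]$ into a half-space of $\R^{2n}$, and it meets the boundary in the two ends. Put a small copy in $\DD$, with its ends on $A$, away from the core and the cocore, and oriented compatibly with $\sigma$.

Let $\Pi$ be the boundary connected sum, along an arc in $A$, of $P\times[-1,1]$ and the core $D^d\times0$. It is a neat submanifold of $\DD$ diffeomorphic to $P\times[-1,1]$, and it meets the cocore once, transversally. Shrinking the added disc gives an isotopy in $\DD$ from $\Pi$ back to $P\times[-1,1]$, with the boundary free to move. We can therefore identify a thin tubular neighbourhood of $\Pi$ with $H$, so that $H\cap V$ consists of the ends and $H\subset\DD$ is still frame-preserving. On the ball $\DD$ the form $\sigma$ is homotopic to a constant one. Hence $\sigma|_H$ is homotopic to $d\lambda_H$.

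\emph{Step 2: digging tunnels.}
In one component of $\partial\Pi$, choose disjoint circles $c_i$ generating $H_1(P)$. Since $\partial\Pi$ has codimension $e\geq3$ in the simply connected manifold $A$, general position gives disjoint embedded $2$-discs in $A$, bounded by the $c_i$, normal to $\partial\Pi$ along $c_i$ and otherwise disjoint from it.

Along $c_i$, the vectors normal to both $\partial\Pi$ and the disc form an oriented bundle of rank $e-1$. It extends to a subbundle of the normal bundle of the disc, because the oriented Grassmannian is simply connected. Extend the disc slightly and thicken it in these directions. We obtain disjoint discs $\Delta_i\subset A$ of dimension $e+1$ that meet $\partial\Pi$ transversally, exactly in $c_i$. We take $H$ thin enough to miss the spheres $\partial\Delta_i$.

Push the interior of each $\Delta_i$ into $V$, and remove from $V$ a thin tubular neighbourhood of the resulting disc. We call these neighbourhoods tunnels, and we call the remaining manifold $V_1$. Removing a boundary-parallel $(e+1)$-disc has the same effect as attaching a trivial handle of index $2n-e-2=d-2$ to a smaller copy of $V$. By induction, $(V_1,\sigma)$ is realizable. The ends of $H$ still lie on $\partial V_1$. By Lemma \ref{lem:attach}, $V_2=V_1\cup H$ is realizable too.

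\emph{Step 3: the complement.}
Let $C_0$ be the closure of $\DD\setminus H$, and let $C$ be the union of $C_0$ and the closed tunnels. Both are simply connected, since $e\geq3$. The Thom isomorphism gives
$$\widetilde H_i(C_0)\cong H_{i+1}(\DD,C_0)\cong H_{i+1-e}(P).$$
This group is zero for $i<e-1$. For $i=e-1$ it is $\ZZ$, generated by the belt sphere $0\times S^{e-1}$, because the cocore meets $\Pi$ once. For $i=e$ it is $H_1(P)$, generated by the spheres $\partial\Delta_i$. Up to homotopy, the tunnels are $(e+1)$-cells attached along these spheres, so $H_e(C)=0$. By the relative Hurewicz theorem, the pair $(C,D^d\times S^{e-1})$ is $e$-connected.

Add an outer collar to $V'$, and let $W$ be the cobordism from $\partial V_2$ to the new boundary $\partial_+W$. It is the union of the collar and $C$, glued along $D^d\times S^{e-1}$. Hence $(W,\partial_+W)$ is $e$-connected. Since $e\leq2n-4$, Theorem \ref{thm:wall} builds $W$ on $\partial V_2$ from handles of index at most $d-1$. By induction, $(V',\sigma)$ is realizable.
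\end{proof}

\section{Existence of singular contact structures with prescribed leaves}\label{sec:existence}

Before proving the Main Theorem, we note that its hypotheses can always be met. In dimensions at least seven it therefore recovers the existence of $b^{2k}$-contact structures from \cite{MO} and of $b$-contact structures in every formal class from \cite{CO}, without making $Z$ convex by approximation.

\begin{corollary}
Let $n\geq3$. Every formal $b^m$-contact form is homotopic to a genuine one. In particular, if $M$ is almost contact and $m$ is even, every closed two-sided hypersurface is a critical set.
\end{corollary}

\begin{proof}
We may assume $Z$ connected. Take a handle decomposition of $Z$ ordered by index. Let $R_+$ consist of all handles of index less than $n$ and some of index $n$. Both pairs $(R_\pm,\Sigma)$ are then $(n-1)$-connected. Introduce a cancelling pair of handles, of indices $(n-1,n)$ or $(n,n+1)$, and put only the first of the two in $R_+$. This changes $\chi(R_+)$ by $(-1)^{n-1}$ or $(-1)^n$. So $\chi(R_+)-\chi(R_-)=2\chi(R_+)-\chi(Z)$ takes every value congruent to $\chi(Z)$ modulo $2$. As $c_n(\xi)$ reduces to $w_{2n}(Z)$, we can achieve \eqref{eq:euler} and apply the Main Theorem. For even $m$ we have ${}^{b^m}TM\cong TM$, which gives the last statement.
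\end{proof}

\begin{proof}[Proof of the Main Theorem]
Lemmas \ref{lem:genuine} and \ref{lem:euler} show that \eqref{eq:euler} is necessary. If it holds, Lemma \ref{lem:euler} provides a split pair in the given homotopy class. Its halves are realizable by Theorem \ref{thm:liouville}, and Theorem \ref{thm:criterion} gives the required $b^m$-contact form.
\end{proof}

\begin{remark}
The proof applies equally to $\tau=dz$. Under the same conditions on the splitting, an almost contact structure on $M$ is homotopic to a smooth contact structure for which $Z$ is convex with positive and negative regions $R_\pm$.
\end{remark}

\section{Open problems}\label{sec:open}

Does the Main Theorem hold for every splitting when $n\geq3$? By Theorem \ref{thm:criterion}, it would be enough to extend Theorem \ref{thm:handle} to the two remaining indices, $2n-2$ and $2n-1$. Conversely, a positive answer would give a Liouville structure on every compact connected almost complex $2n$-manifold $R$ with non-empty boundary: take $Z$ to be the double of $R$, with $M=Z\times S^1$ and $m$ even.

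Our construction stops at $2n-3$ because it uses three normal directions to $P$. One belongs to the domain $L$, and the other two are needed for the Legendrian approximation in Lemma \ref{lem:hyp}. The manifolds $\mathbb{CP}^3\setminus\operatorname{int}D^6$ and $S^5\times[0,1]$ are natural test cases for the two missing indices.

In dimension five, Proposition \ref{prop:five} shows that there are further obstructions. It would be interesting to know whether Theorem \ref{thm:criterion} still holds there.

\appendix
\section{Embedding the solvmanifolds in codimension three}\label{app}

We prove Proposition \ref{prop:embedding}. Let $B$ be the base torus of $Q$ and $\TT=\R^k/\mathcal O$ the fibre. Shrinking $\Lambda$ amounts to pulling $Q$ back to a finite cover of $B$.

\begin{lemma}\label{lem:virtual}
Consider a fibration over a torus whose fibre is homotopy equivalent to a loop space with finite homotopy groups, including $\pi_0$. After passing to a finite cover of the torus, there is a section through any given point.
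\end{lemma}

\begin{proof}
On a finite cover the monodromy preserves the component of the given point. There are then finitely many successive obstructions, each a cohomology class of positive degree with finite abelian local coefficients. A finite cover makes the coefficients constant. The self-covering of the torus given by multiplication by their order then kills the class.
\end{proof}

By the Pontryagin--Thom construction, the framed manifold $Q$ with its identity map defines a stable class $[Q]\in\pi^s_{2k-1}(Q_+)$. The subscript $+$ denotes a disjoint base point.

\begin{lemma}\label{lem:desuspend}
For a suitable $\Lambda$, the class $[Q]$ is the stabilization of a map $y:S^{2k+1}\to S^2\wedge Q_+$.
\end{lemma}

\begin{proof}
Let $\mathcal E_c\to B$ be the bundle associated with $Q$ whose fibre is $\Omega^{k+c}(S^c\wedge\TT_+)$, and let $\mathcal E_\infty$ be the limit under suspension. The fibrewise Pontryagin--Thom construction, applied to the vertical frame, gives a section $x$ of $\mathcal E_\infty$. We will lift $x$ to $\mathcal E_2$, up to homotopy, over a finite cover.

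\emph{One fibre.} The value of $x$ at a point is the class $x_0\in\pi^s_k(\TT_+)$ of the torus with its translation-invariant frame. Splitting one circle at a time gives
$$S^1\wedge\TT_+\simeq\bigvee_{I\subset\{1,\dots,k\}}S^{1+|I|}.$$
Write $\iota_I$ for the inclusions of the spheres and for their suspensions, and $\eta$ for the Hopf map. The invariantly framed circle has class $\iota_{\{1\}}+\iota_\emptyset\eta$. Taking products, $x_0=\sum_I\iota_I\,\eta^{k-|I|}$. The same formula defines a class $y_0\in\pi_{k+2}(S^2\wedge\TT_+)$ which stabilizes to $x_0$. Since $k\geq2$, every term that involves $\eta$ has order at most two. So $y_0$ is rationally the inclusion of the top sphere.

\emph{A multiple of $y_0$ extends.} Let $\Psi$ be the self-map of $\mathcal E_2$ given by composing with a map of degree $2$ on the first circle of $S^1\wedge S^1\wedge\TT_+$. The rational homotopy groups of the fibre are
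$$G_i=\pi_{k+2+i}\Big(\bigvee_I S^{2+|I|}\Big)\otimes\QQ .$$
By the Hilton--Milnor theorem they are spanned by iterated Whitehead products of the $\iota_I$, and $\Psi$ multiplies a product of length $l$ by $2^l$. So the eigenvalue $2$ does not occur on $G_i$ for $i>0$, and on $G_0$ its eigenspace is $\QQ y_0$. The monodromy commutes with $\Psi$ and so preserves this line. It acts trivially on it, because the Hurewicz map identifies the line with $H_k(\TT;\QQ)$.

Thus $y_0\in H^0(B;G_0)$. In the spectral sequence for sections of the bundle of iterated loop spaces $\mathcal E_2$, the differentials of $y_0$ lie in subquotients of $H^{i+1}(B;G_i)$ with $i>0$. They commute with $\Psi$, so they vanish. Hence there is a section through $Dy_0$ for some integer $D>0$.

\emph{Dividing by $D$.} The homotopy groups of the fibre of $\mathcal E_2$ are finitely generated. So fibrewise multiplication by $D$ has a homotopy fibre with finite homotopy groups. Apply Lemma \ref{lem:virtual} to the bundle of homotopy fibres over the section just found. Over a finite cover, we get a section $y'$ of $\mathcal E_2$ through $y_0$.

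The stabilization of $y'$ and the section $x$ are homotopic at one point. The bundle of paths between them has a fibre with the finite homotopy groups $\pi^s_{k+1+i}(\TT_+)$, $i\geq0$. By Lemma \ref{lem:virtual} again, the two sections are homotopic over a further cover.

Finally, regard $y'$ as a map $S^{k+2}\wedge B_+\to S^2\wedge Q_+$. Precompose it with the collapse map of a frame-preserving embedding $B\times D^{k+2}\subset\R^{2k+1}$, and call the result $y$. The same operation applied to $x$ gives $[Q]$, so $y$ stabilizes to $[Q]$.
\end{proof}

The rest is Browder's embedding argument \cite{Br1}. We include it in order to keep track of the frame.

\begin{proof}[Proof of Proposition \ref{prop:embedding}]
Let $U=Q\times D^3$, and let $C_0$ be the mapping cone of $y$. It is simply connected. Map $\partial U$ to $C_0$ by the quotient map $Q\times S^2\to S^2\wedge Q_+$, and let $Y=U\cup_{\partial U}C_0$. The space $U\cup_{\partial U}(S^2\wedge Q_+)=D^3\wedge Q_+$ is contractible. So there is a homotopy equivalence $g:S^{2k+2}\to Y$ whose composite with the collapse onto $U/\partial U=S^3\wedge Q_+$ is the suspension of $y$. This composite has degree one. Poincar\'e duality for $Y$ and for $(U,\partial U)$ then implies, by the five lemma, that $(C_0,\partial U)$ satisfies Poincar\'e duality.

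Make $g$ transverse to $Q\times0$, so that $g^{-1}(U)=Q'\times D^3$. By Lemma \ref{lem:desuspend}, there is a stably framed bordism $W$ over $Q$ from $Q'$ to the framed manifold $Q$. Attach $W\times D^3$ to $S^{2k+2}\times[0,1]$ along $Q'\times D^3\times\{1\}$. The new boundary is a stably framed manifold $U\cup C$. It has a map to $Y$ that is the identity on $U$, sends $C$ to $C_0$, and is framed bordant to $g$.

The surgery obstruction of $C\to C_0$, relative to the boundary, equals that of $U\cup C\to Y$. It is therefore zero. Since $2k+2\geq6$, framed surgeries in the interior of $C$ make $C\to C_0$ a homotopy equivalence \cite{Br2}. Then $U\cup C$ is a homotopy sphere with a stable frame that extends the frame of $U$.

Removing a point of $C$, we obtain an embedding $U\to\R^{2k+2}$. A stable frame on $\R^{2k+2}$ is homotopic to a constant one, so the differential of the embedding is stably null-homotopic. It is null-homotopic because $U$ retracts onto $Q$, which has dimension $2k-1$.
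\end{proof}

\end{document}
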